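# Leading coefficients of embedded planes, and planes of the form $aZ^2+bZ+c$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a field of characteristic zero and let $g\in k[X,Y,Z]$ be such that $k[X,Y,Z]/(g)$ is a polynomial ring in two variables. We prove that, whatever the degree of $g$ in $Z$, its leading coefficient is a polynomial in a single variable of $k[X,Y]$. This answers a question in N. Gupta's ICM 2022 survey. We then prove that $g$ is a variable of $k[X,Y,Z]$ whenever its degree in $Z$ is at most two. Thus the Abhyankar–Sathaye conjecture holds for all quadratic planes.

## 1. Introduction

We write $R^{[n]}$ for a polynomial ring in $n$ variables over a ring $R$. Let $k$ be a field of characteristic zero. A polynomial $g\in k[X,Y,Z]$ is a *plane* if $k[X,Y,Z]/(g)=k^{[2]}$, and a *variable* if $k[X,Y,Z]=k[g]^{[2]}$.

**Question 1.** Is every plane a variable?

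This is the Abhyankar–Sathaye conjecture in three variables. In two variables the conjecture is the theorem of Abhyankar–Moh and Suzuki. The recent preprint [OA] gives counterexamples in four or more variables, so Question 1 is the remaining case. Write
$$g=a_mZ^m+\dots+a_1Z+a_0,\qquad a_i\in k[X,Y],\quad a_m\neq0 .$$
The answer is known to be affirmative when

1. $m=1$ (Sathaye [Sa1]; Russell [Ru] in every characteristic);
2. $g=bZ^m-a$ (Wright [Wr] for algebraically closed $k$; Das and Dutta [DD] for any $k$);
3. $a_1,\dots,a_m$ have a non-constant common factor (Russell and Sathaye [RS]).

Planes of total degree at most four have also been classified; see [Ku] and the references there.

In cases (1)–(3), the coefficient $a_m$ turns out to be a polynomial in one variable. Accordingly, Gupta [Gu, Questions 4A and 4B] divides Question 1 into two parts.

**Question 2.** If $g$ is a plane, is there a variable $X_0$ of $k[X,Y]$ with $a_m\in k[X_0]$?

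**Question 3.** Is a plane with $a_m\in k[X]$ a variable?

Sangines Garcia [SG] answered Question 2 for $m=2$; Bhatwadekar and Gupta found another proof (see [Gu]). To our knowledge, Question 2 was open for $m\ge3$ and Question 3 for $m\ge2$. We settle Question 2 in all degrees (Theorem 6.1).

**Theorem A.** *Let $k$ be a field of characteristic zero and $g=a_mZ^m+\dots+a_0$ a plane with $a_m\ne0$. Then $k[X,Y]=k[X_0]^{[1]}$ and $a_m\in k[X_0]$ for some $X_0\in k[X,Y]$.*

We then settle Question 3, and hence Question 1, for $m=2$ (Theorem 6.2).

**Theorem B.** *Let $k$ be a field of characteristic zero. Every plane $g=aZ^2+bZ+c$ with $a,b,c\in k[X,Y]$ is a variable of $k[X,Y,Z]$.*

Question 1 remains open for $m\geq 3$.

Over $\mathbb C$, the curve $a_m=0$ is the set over which the projection of the plane to the $(X,Y)$-plane is not proper. Its components are images of the affine line, by a theorem of Jelonek [Je]. The new point is that they are limits of *embedded* discs lying in the sections $Z=\lambda$, and such limits can have neither cusps nor crossings. For Theorem B we study the hyperelliptic sections $X=\lambda$. Unless one of them is a union of lines, we find coordinates in which $g$ is linear.

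Section 2 collects the tools, and Section 3 treats limits of embedded discs. Sections 4 and 5 prove Theorems A and B over $\mathbb C$. Section 6 passes to arbitrary fields of characteristic zero.

## 2. Preliminaries

Until Section 6 the ground field is $\mathbb C$. A *line* is a closed curve isomorphic to $\mathbb A^1$. For a plane $g$ we put
$$B=\mathbb C[X,Y,Z]/(g)=\mathbb C[u,v],\qquad P=\operatorname{Spec}B,\qquad K=\mathbb C(u,v),$$
and $x,y,z$ denote the images of $X,Y,Z$. Since $P$ is smooth, the form $dx\wedge dy/g_Z$ is regular and nowhere zero on $P$. Hence
$$dx\wedge dy=\gamma\, g_Z\,du\wedge dv\qquad\text{for some }\gamma\in\mathbb C^*. \tag{2.1}$$

We use the following known results.

**Theorem 2.1** ([AM], [Su]). *If $\xi,\eta\in\mathbb C[s]$ are non-constant and generate $\mathbb C[s]$, then one of their degrees divides the other. Every line in $\mathbb C^2$ is the zero set of a variable.*

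It follows that a disjoint union of lines in $\mathbb C^2$ is the zero set of a polynomial in one variable. Indeed, a variable defining one of the lines has no zero on the others, and so is constant on each.

**Theorem 2.2** ([Mo]). *If $f\in\mathbb C[u,v]$ is irreducible with one place at infinity, then so is $f-\lambda$ for every $\lambda\in\mathbb C$.*

**Theorem 2.3.** *A plane $g$ is a variable in each of the following cases:*

1. *$\deg_Zg\le1$;*
2. *$g=Z^2-D$ with $D\in\mathbb C[X,Y]$;*
3. *$a_1,\dots,a_m$ have a non-constant common factor.*

These are [Sa1], [Wr] and [RS, Theorem 3.6]. The case $\deg_Zg=0$ follows from cancellation for the line [AEH] and Theorem 2.1.

**Lemma 2.4.** *If, for some $\lambda$, the section $g(\lambda,Y,Z)=0$ of a plane is a non-empty disjoint union of lines, then $g$ is a variable.*

*Proof.* After an automorphism of $\mathbb C[Y,Z]$ we have $g(\lambda,Y,Z)\in\mathbb C[Y]$. Then $X-\lambda$ divides $a_i$ for all $i\ge1$, and Theorem 2.3 applies. ∎

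A discrete valuation of $K/\mathbb C$ is *divisorial* if its residue field is transcendental over $\mathbb C$. The next description is standard; for its use in studying non-proper maps see [Ch].

**Lemma 2.5.** *Let $\nu$ be a divisorial valuation of $K$ that is negative on some element of $B$. After possibly interchanging $u$ and $v$, there are integers $N\ge1$ and $L$, and $\psi\in\mathbb C[t,t^{-1}]$, such that the substitution*
$$u=t^{-N},\qquad v=\psi(t)+wt^L \tag{2.2}$$
*makes $\operatorname{ord}_t$ a positive multiple of $\nu$.*

*Proof.* We may assume $\nu(u)<0$. Let $F$ be an algebraic closure of $\mathbb C(u)$. Extend $\nu$ to $F(v)$, and embed the valued field $F$ in the field of Puiseux series in $1/u$.

Some element of $F(v)$ has transcendental residue. Factor its numerator and denominator into linear factors, and give each factor value zero by dividing it by a rational power of $u$. We find an element $w=(v-\psi)/u^\sigma$, with $\psi\in F$ and $\sigma\in\mathbb Q$, whose residue is transcendental. We may truncate $\psi$ to a finite sum without losing this property.

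Choose a common denominator $N$ for the exponents and put $t=u^{-1/N}$. As the residue of $w$ is transcendental, the valuation on $\mathbb C(w,t)$ is a multiple of $\operatorname{ord}_t$. ∎

Under (2.2), each non-zero $h\in B$ becomes an element of $\mathbb C[w,t,t^{-1}]$. We write $\tilde h$ for the coefficient of its lowest power of $t$. Thus $\tilde h$ is a *polynomial* in $w$. Also
$$du\wedge dv=-Nt^{L-N-1}\,dt\wedge dw. \tag{2.3}$$

On a normal surface we use Mumford's rational intersection numbers [Mu]. For a singular point $s$, let $\Delta(s)$ be the absolute value of the determinant of the intersection matrix of the exceptional curves in a resolution. Put $\Delta(s)=1$ if $s$ is smooth. This positive integer equals $p$ for a cyclic quotient singularity of order $p$. If two distinct curves meet only at $s$, their intersection number lies in $\Delta(s)^{-1}\mathbb Z$.

**Lemma 2.6.** *Let $\overline P$ be a complete normal surface containing $P\cong\mathbb C^2$ as an open set, and let $C_1,\dots,C_l$ be the components of $\overline P\setminus P$. Then two distinct $C_i$ meet in at most one point, and*
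$$|\det(C_i\cdot C_j)|\cdot\prod_s\Delta(s)=1 .$$

*Proof.* Choose a resolution that is an isomorphism over $P$ and has simple normal crossing boundary. As for every such completion of $\mathbb C^2$, the boundary is a tree of rational curves. The fibres of the resolution are connected, so the first assertion follows.

Since $B$ is factorial with constant units, the boundary curves form a basis of the Picard group of the resolution. This group is unimodular because the surface is rational. Mumford's matrix is the Schur complement of the block of exceptional curves, which gives the formula. ∎

The last lemma is a special case of a result of Kaliman [Ka]. We include the short proof.

**Lemma 2.7.** *Let $f\in\mathbb C[u,v]$ have irreducible general fibre. If its generic fibre, a curve over $\mathbb C(f)$, has only one place at infinity, then that place has degree one.*

*Proof.* Let $e$ be the degree of the place. Take a simple normal crossing completion on which $f$ is a morphism to $\mathbb P^1$. The fibre class has intersection number $e$ with one boundary curve and $0$ with the others. By unimodularity it is divisible by $e$ in the Picard group. The fibre $F_\infty$ over $\infty$ lies in the boundary, so all its multiplicities are divisible by $e$.

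The normalized base change obtained by adjoining $f^{1/e}$ is therefore étale near $F_\infty$. Since $F_\infty$ is a tree of rational curves, the new fibre over $\infty$ has $e$ connected components. The general fibre is connected, so $e=1$. ∎

## 3. Limits of embedded discs

Let $\Omega$ be a disc or $\mathbb C$. Call a non-constant holomorphic map $\phi:\Omega\to\mathbb C^2$ a *limit of embeddings* if, on every relatively compact subdisc, it is a uniform limit of injective holomorphic immersions.

The following proposition is an analytic counterpart of Sathaye's results on the specialization of lines over a discrete valuation ring [Sa2]. We use the fact that an isolated zero of a holomorphic map $\mathbb C^2\to\mathbb C^2$ persists under small perturbations.

**Proposition 3.1.** *Let $\phi$ be a limit of embeddings.*

1. *If $\phi(w_1)=\phi(w_2)$, the germs of $\phi$ at $w_1$ and $w_2$ have the same image.*
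2. *The image of every germ of $\phi$ is smooth.*

*Proof.* (1) Otherwise $w_1\neq w_2$, and $(w_1,w_2)$ is an isolated zero of $\phi(s_1)-\phi(s_2)$. Its persistence contradicts the injectivity of the approximating maps.

(2) Say that a germ has *type* $(m,n)$ if $m<n$, $m\nmid n$, and after a polynomial automorphism of $\mathbb C^2$ its two components vanish to orders $m$ and $n$. Then $m\ge2$, and $m$ is the order of the germ.

A germ with singular image has a type. To see this, take a first component of least order, and subtract multiples of its powers from the second component. If no order indivisible by the first ever appears, the second component is a power series in the first, and the image is smooth.

Suppose (2) is false. Among all germs of all limits of embeddings, choose one whose type $(m,n)$ is lexicographically least. We may write it as
$$\phi=(w^m+\cdots,\;w^n+\cdots).$$
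Let $\phi_j=(x_j,y_j)$ be injective immersions tending to $\phi$ near $0$.

*Normalization.* By Hurwitz's theorem, the derivative $x_j^{(m-1)}$ has a zero tending to $0$. Translate $w$ to put this zero at $0$, and subtract a constant so that $x_j(0)=0$.

Next subtract from $y_j$ a polynomial in $x_j$ of degree less than $n/m$, chosen to remove the terms $w^{im}$ with $0\le im<n$. This requires solving a linear system whose matrix tends to a unitriangular matrix and whose right side tends to $0$. So it is possible for large $j$, and the correction tends to $0$.

We now have injective immersions, still tending to $\phi$, with
$$x_j=\sum_i\alpha_{ji}w^i,\qquad y_j=\sum_i\beta_{ji}w^i,$$
where
$$\alpha_{j0}=\alpha_{j,m-1}=0,\qquad \beta_{j,im}=0\quad(0\le im<n). \tag{3.1}$$

*Rescaling.* Put
$$r_j=\max\Bigl(\max_{i<m}|\alpha_{ji}|^{1/(m-i)},\ \max_{i<n}|\beta_{ji}|^{1/(n-i)}\Bigr).$$
Then $r_j\to0$, and $r_j>0$ because $\phi_j'(0)\ne0$. The maps
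$$w\longmapsto\bigl(r_j^{-m}x_j(r_jw),\ r_j^{-n}y_j(r_jw)\bigr)$$
are injective immersions on discs exhausting $\mathbb C$. By Cauchy's estimates, a subsequence converges locally uniformly to a pair $(\xi,\eta)$ of monic polynomials of degrees $m$ and $n$. This pair is a limit of embeddings and satisfies (3.1). By the choice of $r_j$, it differs from $(w^m,w^n)$.

Let $\Gamma$ be the image of $(\xi,\eta)$. If $\Gamma$ were smooth it would be a line, and Theorem 2.1 would give $m\mid n$. So $\Gamma$ is singular. By (1) it has only one branch at each point. Hence the germ of $(\xi,\eta)$ at some point $w_0$ has singular image.

This germ has order at most $\deg\xi=m$. By minimality its order is exactly $m$, so $\xi=(w-w_0)^m+\text{const}$. Now (3.1) gives $w_0=0$ and $\xi=w^m$. Therefore $\eta\ne w^n$, and $n_0=\operatorname{ord}_0\eta$ satisfies $m\le n_0<n$. By (3.1), $m\nmid n_0$. The germ thus has type $(m,n_0)$, contradicting minimality. ∎

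## 4. The leading coefficient of a plane over $\mathbb C$

**Theorem 4.1.** *Let $g=a_mZ^m+\dots+a_0\in\mathbb C[X,Y,Z]$ be a plane with $a_m\neq0$. Then $a_m$ is a polynomial in a variable of $\mathbb C[X,Y]$.*

*Proof.* If $m=0$, then $g$ is a variable of $\mathbb C[X,Y]$ by [AEH] and Theorem 2.1. Let $m\ge1$. It suffices to prove that the components of $a_m=0$ are pairwise disjoint lines. Let $f$ be a prime factor of $a_m$, and let $C$ be the curve $f=0$.

*Step 1: a parametrization.* As $g$ is irreducible, $f$ does not divide every $a_i$. Hence $z$, whose minimal polynomial over $\mathbb C(X,Y)$ is $g/a_m$, is not integral over $\mathbb C[X,Y]_{(f)}$. So the $f$-adic valuation has an extension $\nu$ to $K$ with $\nu(z)<0$.

Apply Lemma 2.5 to $\nu$. Then $x,y\in\mathbb C[w,t]$, and
$$\phi(w)=\bigl(x(w,0),\,y(w,0)\bigr)$$
is a polynomial map of $\mathbb C$ onto $C$. Moreover,
$$z=t^{-e}\bigl(\tilde z(w)+t\,z_1(w,t)\bigr),\qquad e>0,\quad z_1\in\mathbb C[w,t].$$

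We claim that $\tilde z$ is constant. Suppose $\tilde z(w_0)=0$. The curve $\tilde z+tz_1=0$ then has a branch through $(w_0,0)$ that does not lie in $t=0$. Along this branch $x,y,z$ stay bounded, while $u=t^{-N}$ tends to infinity. This is impossible because $u$ is a polynomial in $x,y,z$. Thus $\tilde z\in\mathbb C^*$.

*Step 2: discs in horizontal sections.* For large $\lambda\in\mathbb C$, choose $\tau$ with $\tilde z\,\tau^{-e}=\lambda$, and put $t=\tau s$. The equation $z=\lambda$ becomes
$$s^e=1+\tilde z^{-1}\tau s\,z_1(w,\tau s).$$
Fix a disc in the $w$-plane. For large $\lambda$, the implicit function theorem gives a holomorphic solution $s(w)$ on this disc, tending uniformly to $1$ as $\lambda\to\infty$. Substituting $t=\tau s(w)$ in (2.2) maps the disc into $P\cap\{Z=\lambda\}$.

This map is an immersion by (2.3). It is also injective: since $s$ is close to $1$, the value of $u$ determines $t$, and then $v$ determines $w$.

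The section $P\cap\{Z=\lambda\}$ is embedded in the $(X,Y)$-plane as the curve $g(X,Y,\lambda)=0$. We therefore obtain injective immersions $\phi_\lambda$ of the disc into $\mathbb C^2$, with image in this curve, and $\phi_\lambda\to\phi$. By Proposition 3.1, $C$ is smooth. Being an image of $\mathbb A^1$, it is a line.

*Step 3: disjointness.* Let $C'$ be another component, with corresponding maps $\phi'$ and $\phi'_\lambda$. Suppose $\phi(w_1)=\phi'(w_2)$. Then $(w_1,w_2)$ is an isolated zero of $\phi(s_1)-\phi'(s_2)$. For large $\lambda$, the zero set of $\phi_\lambda(s_1)-\phi'_\lambda(s_2)$ in a small ball around this point is non-empty and compact, hence finite.

On the other hand, the curve $g(X,Y,\lambda)=0$ is smooth for large $\lambda$, by generic smoothness of $z:P\to\mathbb A^1$. Both $\phi_\lambda$ and $\phi'_\lambda$ are local biholomorphisms into this curve, so their coincidence set has no isolated point. This contradiction shows that $C\cap C'=\emptyset$. ∎

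## 5. Planes of the form $aZ^2+bZ+c$ over $\mathbb C$

Let $g=aZ^2+bZ+c$ be a plane with $a\neq0$. By Theorem 4.1 we may assume $a\in\mathbb C[X]$. If $a$ is constant, completing the square reduces us to Theorem 2.3(2). In view of Lemma 2.4, we assume in Lemmas 5.1–5.4 that

$(\ast)$ *$a\in\mathbb C[X]$ is non-constant, and no section $g(\lambda,Y,Z)=0$ is a disjoint union of lines.*

Put
$$D=b^2-4ac,\qquad W=g_Z=2aZ+b,\qquad\text{so that}\qquad 4ag=W^2-D .$$
When $a(\lambda)\ne0$, the section $X=\lambda$ is the curve $W^2=D(\lambda,Y)$. Auxiliary polynomials such as $W$ and their images in $B$ will be denoted by the same letter.

**Lemma 5.1.** *After a substitution $Y\mapsto\beta Y+h(X)$ with $\beta\in\mathbb C^*$, we have*
$$D=Y^{2n}+d_2(X)Y^{2n-2}+\dots+d_{2n}(X)$$
*for some $n\ge1$. Moreover, $D$ is squarefree.*

*Proof.* Since $g$ is irreducible, $D\ne0$. Let $d=\deg_YD$, and let $\delta(X)$ be the coefficient of $Y^d$ in $D$. If $d\le1$, the general section is one line or two disjoint lines, contrary to $(\ast)$. So $d\ge2$. The general section is smooth, so $D(\lambda,Y)$ is squarefree for general $\lambda$. In particular the general section is irreducible.

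Suppose $d$ is odd. Then the general section has one place at infinity. By Theorem 2.2, applied to $x\in\mathbb C[u,v]$, every section is irreducible with one place at infinity. At a root $\lambda$ of $a$ the section is $b(\lambda,Y)Z+c(\lambda,Y)=0$, and an irreducible curve of this form with one place at infinity is a line. This contradicts $(\ast)$. Hence $d=2n$.

Let $\nu$ be any extension to $K$ of the valuation $-\deg_Y$ of $\mathbb C(X,Y)$, and apply Lemma 2.5. Then
$$x=\tilde x+\cdots,\qquad y=\tilde y\,t^{-\kappa}+\cdots,$$
with $\kappa>0$. The polynomial $\tilde x$ is non-constant, because $\nu$ is trivial on $\mathbb C(X)$. The lowest term of $dx\wedge dy$ is $\kappa\,\tilde x'\tilde y\,t^{-\kappa-1}dt\wedge dw$. So (2.1), (2.3) and $W^2=D$ give
$$\tilde x'\,\tilde y=\gamma_1\widetilde W,\qquad \widetilde W^2=\delta(\tilde x)\,\tilde y^{2n},\qquad \gamma_1\in\mathbb C^*. \tag{5.1}$$
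Thus $(\tilde x')^2=\gamma_1^2\,\delta(\tilde x)\,\tilde y^{2n-2}$. Comparing degrees in $w$, we get $\deg\delta\le1$.

If $\deg\delta=1$, the generic fibre of $x$ has a single place at infinity, with residue field $\mathbb C(X)(\sqrt\delta)$. This place has degree two, contradicting Lemma 2.7. So $\delta$ is constant.

Scale $Y$ to make $\delta=1$, and translate $Y$ to remove the term in $Y^{2n-1}$. Since $D$ is monic in $Y$ and $D(\lambda,Y)$ is squarefree for general $\lambda$, the polynomial $D$ is squarefree. ∎

Let $R\in\mathbb C[X,Y]$ be the polynomial part of the expansion of $\sqrt D=Y^n+\cdots$ in descending powers of $Y$. Then $D-R^2$ is non-zero and has $Y$-degree less than $n$.

**Lemma 5.2.** *There is a factorization $a=a_+a_-$ into coprime polynomials such that $a_\pm$ divides $b\mp R$. Moreover, if $n\ge2$ then $\deg a_\pm\le1$.*

*Proof.* Let $(X-\lambda)^e$ be the exact power of $X-\lambda$ dividing $a$. Then
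$$(b-R)(b+R)\equiv D-R^2\pmod{(X-\lambda)^e}.$$
Since $b(\lambda,Y)^2=D(\lambda,Y)$, one of $b\pm R$, say $b+R$, has degree $n$ at $X=\lambda$. Suppose $b-R=(X-\lambda)^ih$ with $i<e$ and $h(\lambda,Y)\neq0$. Modulo $(X-\lambda)^{i+1}$, the left side then has $Y$-degree at least $n$, while the right side has $Y$-degree less than $n$. So $(X-\lambda)^e$ divides $b-R$. Sorting the roots of $a$ by the sign that occurs gives the factorization.

Consequently
$$U_\pm=\frac{W\mp R}{a_\pm}=2a_\mp Z+\frac{b\mp R}{a_\pm}$$
are polynomials in $X,Y,Z$.

Let $n\ge2$. The valuation $-\deg_Y$ has two extensions to $K$, at which $W/Y^n$ has residue $-1$ and $+1$ respectively. For the first, (5.1) and the relation $a_+U_+=W-R$ give
$$\tilde x'=-\gamma_1\tilde y^{\,n-1},\qquad a_+(\tilde x)\,\widetilde U_+=-2\tilde y^{\,n}.$$
Therefore
$$\deg a_+\cdot\deg\tilde x\le n\deg\tilde y=\frac n{n-1}(\deg\tilde x-1)<2\deg\tilde x ,$$
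and $\deg a_+\le1$. The second extension gives $\deg a_-\le1$ in the same way. ∎

We keep the notation $U_\pm$. By the lemma, $D=R^2+aS$ for some non-zero $S\in\mathbb C[X,Y]$. Thus
$$4g=U_+U_--S,\qquad a_-U_--a_+U_+=2R,\qquad \deg_YS<n. \tag{5.2}$$

### A completion of $P$

Assume now that $n\ge2$. Then $a$ is squarefree of degree $r\in\{1,2\}$.

Since $a$ divides $D-R^2\neq0$, we have $D\notin\mathbb C[Y]$. Write
$$\max_j\frac{\deg d_j}{j}=\frac qp$$
with $p,q$ coprime positive integers. Give $X$ weight $p$ and $Y$ weight $q$. We write $\operatorname{wt}$ for weighted degree and $h^*$ for the top weighted form of $h$. Then
$$\operatorname{wt}D=2nq,\qquad \operatorname{wt}R=nq,\qquad D^*\ne Y^{2n}.$$
Either $D^*=(R^*)^2$, or $D^*$ is not a square and $\operatorname{wt}(aS)=2nq$. Put
$$\varepsilon=2nq-rp .$$

Let $\Sigma$ be the toric completion of the $(X,Y)$-plane with two boundary curves: $H$, belonging to $-\deg_Y$, and $M$, belonging to $-\operatorname{wt}$. Its fan has rays $(1,0)$, $(0,1)$, $(-p,-q)$, $(0,-1)$. The function $X$ is a morphism $\Sigma\to\mathbb P^1$ whose fibre at infinity is $pM$, and
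$$M^2=0,\qquad H\cdot M=\frac1p,\qquad H^2=-\frac qp .$$
The point $s_\infty=H\cap M$, and the point $s_0$ where $M$ meets the closure of $Y=0$, are cyclic quotient points of order $p$. All other points of $\Sigma$ are smooth.

Let $V$ be the normalization of $\Sigma$ in $K=\mathbb C(X,Y)(\sqrt D)$. The function $D/Y^{2n}$ is regular near $H$ and equals $1$ on $H$. So $V\to\Sigma$ is étale over $H$, and the preimage of $H$ consists of two disjoint copies $H_\pm$, on which $W/Y^n=\mp1$. In particular, $V$ has two cyclic quotient points of order $p$ over $s_\infty$.

Since $D$ has even order along $M$, the cover is unramified at the generic point of $M$. The preimage of $M$ is irreducible if $D^*$ is not a square, and has two components otherwise.

Let $\widehat P$ be the closure of $P$ in $\mathbb C^2\times\mathbb P^1$. With $T=1/Z$, its equation is $a+bT+cT^2=0$. It is smooth because $a$ is squarefree. The complement $\widehat P\setminus P$ consists of the curves
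$$E_\pm=\{a_\pm=0,\ T=0\},$$
where $E_\pm$ is absent if $a_\pm$ is constant.

The map $\widehat P\to\mathbb C^2$ is proper, and it is finite away from the finitely many points $a=b=c=0$. So $\widehat P$ and $V$ agree over the rest of $\mathbb C^2$. Replacing the part of $V$ over $\mathbb C^2$ by $\widehat P$, we obtain a complete normal surface $\overline P\supset P$.

On $E_\pm$ we have $W=-b=\mp R$. Hence its closure, still denoted by $E_\pm$, meets $H_\pm$ transversally at a smooth point and meets no other boundary curve. In a neighbourhood of this complete curve, the divisor of $1/U_\pm$ is $E_\pm+nH_\pm$. At finite points this follows from $U_\pm=2a_\mp Z+(b\mp R)/a_\pm$, and at the point on $H_\pm$ it follows from $U_\pm=(W\mp R)/a_\pm$. Thus
$$E_\pm^2=-n,\qquad E_\pm\cdot H_\pm=1,\qquad H_\pm^2=-\frac qp .$$

In the intersection matrix of the boundary, eliminate the rows and columns of the $r$ curves $E_\pm$. This takes a factor $(-n)^r$ out of the determinant and replaces $H_\pm^2$ by
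$$h_\pm=-\frac qp+\frac{\deg a_\pm}{n},\qquad\text{where}\quad h_++h_-=-\frac{\varepsilon}{np}. \tag{5.3}$$

**Lemma 5.3.** *If $n\geq2$, then $D^*$ is not a square.*

*Proof.* Suppose $D^*=(R^*)^2$. Let $M_\pm$ be the component over $M$ that meets $H_\pm$.

The closure of $D=0$ lies in the branch locus. It meets $M$ in one point for each distinct irreducible factor of $R^*$, and $M_+$ meets $M_-$ over every such point. By Lemma 2.6, there is only one such factor. It is not $Y$, since $D^*\neq Y^{2n}$. Hence
$$R^*=(Y^p-\theta X^q)^{n/p},\qquad \theta\ne0,\quad p\mid n .$$
Also $p\ge2$, because $D$ has no term in $Y^{2n-1}$.

The function $D/(X^{nq/p})^2$ is a unit at $s_0$, so the cover is étale over $s_0$. Thus $\overline P$ has four cyclic quotient points of order $p$, lying over $s_0$ and $s_\infty$. Its only other possible singular point is $s_1=M_+\cap M_-$.

Put $\Delta=\Delta(s_1)$ and $\mu=M_+\cdot M_-$. Then $\mu\Delta$ is an integer. Since $M_++M_-$ is proportional to a fibre of $x$, we have $M_\pm^2=-\mu$. After the elimination (5.3), the matrix of $H_+,M_+,M_-,H_-$ is
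$$\begin{pmatrix}h_+&1/p&0&0\\ 1/p&-\mu&\mu&0\\ 0&\mu&-\mu&1/p\\ 0&0&1/p&h_-\end{pmatrix},$$
with determinant $p^{-4}+\mu(h_++h_-)p^{-2}$. Lemma 2.6 now gives
$$\pm1=n^rp^4\Delta\bigl(p^{-4}+\mu(h_++h_-)p^{-2}\bigr)=n^r\Delta-(\mu\Delta)\,n^{r-1}p\,\varepsilon .$$
The right side is divisible by $p\ge2$, a contradiction. ∎

**Lemma 5.4.** *If $n\ge2$, then $\deg a=1$, and $R$ and $S$ have degree at most one in $X$.*

*Proof.* By Lemma 5.3, we have $\operatorname{wt}S=\varepsilon$, so $\varepsilon\ge0$. Also the preimage $M'$ of $M$ is irreducible, with $(M')^2=0$ and $M'\cdot H_\pm=1/p$. After the elimination (5.3), the matrix of $H_+,H_-,M'$ is
$$\begin{pmatrix}h_+&0&1/p\\ 0&h_-&1/p\\ 1/p&1/p&0\end{pmatrix},$$
with determinant $-(h_++h_-)/p^2=\varepsilon/(np^3)$.

The two points over $s_\infty$ contribute $p^2$ to $\prod_s\Delta(s)$, and every other factor is at least $1$. So Lemma 2.6 yields
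$$0<n^{r-1}\varepsilon\le p. \tag{5.4}$$

Suppose $r=2$. Then $\varepsilon>0$ means $nq>p$, and (5.4) gives
$$0<\operatorname{wt}S\le p/n<\min(p,q).$$
No polynomial has such a weighted degree. Hence $r=1$.

Now (5.4) says $\operatorname{wt}S=2nq-p\le p$. Therefore $\operatorname{wt}R=nq\le p$ as well. Since $X$ has weight $p$, both $R$ and $S$ have degree at most one in $X$. ∎

**Theorem 5.5.** *Every plane $g\in\mathbb C[X,Y,Z]$ with $\deg_Zg\le2$ is a variable.*

*Proof.* By Theorem 2.3 and the reductions at the start of this section, we may assume $(\ast)$ and use (5.2).

Suppose $n=1$. Then $R=Y$ and $S\in\mathbb C[X]$. The second relation in (5.2) shows that $Y\in\mathbb C[X,U_+,U_-]$. Since $a_+$ and $a_-$ are comaximal, the definition of $U_\pm$ shows that $Z$ lies in this ring too. So $X,U_+,U_-$ are coordinates, and $4g=U_+U_--S(X)$ is linear in $U_+$.

Suppose $n\ge2$. By Lemma 5.4 and symmetry, we may take $a_+=a$ and $a_-=1$. Then $X,Y,U_+$ are coordinates, and (5.2) becomes
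$$4g=a(X)\,U_+^2+2R(X,Y)\,U_+-S(X,Y).$$
By Lemma 5.4 this has degree one in $X$.

In both cases $g$ is a variable by Theorem 2.3(1). ∎

**Example 5.6.** The case $n\geq2$ occurs for every $n$. Let $g=XZ^2+b(Y)Z+Y$ with $\deg b=n$. In $B$, the element $y$ is divisible by $z$, so
$$v=x+\frac{b(y)-b(0)}{z}\in B .$$
Then $y=-z(b(0)+zv)$ and $x\in\mathbb C[z,v]$, so $B=\mathbb C[z,v]$. The general section $X=\lambda$ has genus $n-1$, and $(p,q)=(2n-1,1)$.

## 6. Planes over a field of characteristic zero

We use two descent results for a field $k$ of characteristic zero with algebraic closure $\bar k$.

- If $h\in k[X,Y]\setminus k$ is a polynomial in a variable of $\bar k[X,Y]$, then it is a polynomial in a variable of $k[X,Y]$ ([DD, Lemma 4.2]).
- If $A$ is an algebra over $k[T]$ with $A\otimes_k\bar k=\bar k[T]^{[2]}$, then $A=k[T]^{[2]}$ ([Du, Remark 8]).

**Theorem 6.1.** *Let $k$ be a field of characteristic zero and $g\in k[X,Y,Z]$ a plane. Then the leading coefficient of $g$ in $Z$ is a polynomial in a variable of $k[X,Y]$.*

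**Theorem 6.2.** *Let $k$ be a field of characteristic zero and $g\in k[X,Y,Z]$ a plane with $\deg_Zg\le2$. Then $k[X,Y,Z]=k[g]^{[2]}$.*

*Proof of both theorems.* The polynomial $g$ and an isomorphism $k[X,Y,Z]/(g)\cong k^{[2]}$ are defined over a finitely generated subfield $k_0$ of $k$. Embed $\bar k_0$ in $\mathbb C$. By Theorems 4.1 and 5.5, the conclusions hold over $\mathbb C$.

Once the degrees are bounded, each conclusion says that a finite system of polynomial equations over $k_0$ has a solution. The unknowns are the coefficients of an automorphism and its inverse and, for Theorem 6.1, those of a polynomial in one variable. By the Nullstellensatz there is a solution in $\bar k_0$. The descent results above give the conclusions over $k_0$, and extension of scalars gives them over $k$. ∎

**Remark 6.3.** Theorem 6.2 fails in positive characteristic, already for the non-rectifiable lines $g\in k[X,Y]$ of Segre and Nagata; compare [DD, Remark 4.6].

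**Remark 6.4.** Let $A$ be a $\mathbb Q$-algebra, and suppose that $A[X,Y,Z]/(g)=A^{[2]}$ with $\deg_Zg\le2$. By Theorem 6.2, $g$ is a variable over the residue field of every prime of $A$. Our argument does not show that $g$ is a variable over $A$. In particular, it does not decide the example of Bhatwadekar and Dutta recalled in [DD, Remark 3.3].

By Theorem A, Question 1 is equivalent to Question 3. Its first case not covered by Theorem B is the following.

**Question 6.5.** Is every plane of the form $a(X)Z^3+b(X,Y)Z^2+c(X,Y)Z+d(X,Y)$ a variable?

## References

[AEH] S. S. Abhyankar, P. Eakin, W. Heinzer, *On the uniqueness of the coefficient ring in a polynomial ring*, J. Algebra 23 (1972), 310–342.

[AM] S. S. Abhyankar, T. T. Moh, *Embeddings of the line in the plane*, J. Reine Angew. Math. 276 (1975), 148–166.

[Ch] Nguyen Van Chau, *Non-zero constant Jacobian polynomial maps of $\mathbb C^2$*, Ann. Polon. Math. 71 (1999), 287–310.

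[DD] P. Das, A. K. Dutta, *Planes of the form $b(X,Y)Z^n-a(X,Y)$ over a DVR*, J. Commut. Algebra 3 (2011), 491–509.

[Du] A. K. Dutta, *On separable $\mathbb A^1$-forms*, Nagoya Math. J. 159 (2000), 45–51.

[Gu] N. Gupta, *The Zariski Cancellation Problem and related problems in Affine Algebraic Geometry*, Proceedings of the ICM 2022; arXiv:2208.14736.

[Je] Z. Jelonek, *The set of points at which a polynomial map is not proper*, Ann. Polon. Math. 58 (1993), 259–266.

[Ka] S. Kaliman, *Two remarks on polynomials in two variables*, Pacific J. Math. 154 (1992), 285–295.

[Ku] E. Kurz, *Quartic hypersurfaces of $\mathbb A^3$ isomorphic to the affine plane*, arXiv:2611.30929.

[Mo] T. T. Moh, *On analytic irreducibility at $\infty$ of a pencil of curves*, Proc. Amer. Math. Soc. 44 (1974), 22–24.

[Mu] D. Mumford, *The topology of normal singularities of an algebraic surface and a criterion for simplicity*, Publ. Math. IHÉS 9 (1961), 5–22.

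[OA] OpenAI, *An explicit noncoordinate polynomial with affine three-space zero fibre*, preprint (2026), github.com/openai/math.

[Ru] P. Russell, *Simple birational extensions of two dimensional affine rational domains*, Compositio Math. 33 (1976), 197–208.

[RS] P. Russell, A. Sathaye, *On finding and cancelling variables in $k[X,Y,Z]$*, J. Algebra 57 (1979), 151–166.

[SG] L. M. Sangines Garcia, *On quadratic planes*, Ph.D. thesis, McGill University, 1983.

[Sa1] A. Sathaye, *On linear planes*, Proc. Amer. Math. Soc. 56 (1976), 1–7.

[Sa2] A. Sathaye, *Polynomial ring in two variables over a D.V.R.: a criterion*, Invent. Math. 74 (1983), 159–168.

[Su] M. Suzuki, *Propriétés topologiques des polynômes de deux variables complexes, et automorphismes algébriques de l'espace $\mathbb C^2$*, J. Math. Soc. Japan 26 (1974), 241–257.

[Wr] D. Wright, *Cancellation of variables of the form $bT^n-a$*, J. Algebra 52 (1978), 94–100.
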